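\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\q}{\mathbf{q}}
\begin{document}
\title{Nonradial instability of collapsing rings for focusing NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider radial solutions to
$$iu_t+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^N,\quad N=2,3,\quad 1+4/N<p<5,$$
that blow up on a thin sphere shrinking to a point. Such collapsing rings were constructed by Merle, Rapha\"el and Szeftel, and have been conjectured to be unstable to nonradial perturbations.

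We prove this conjecture in the range above. Arbitrarily small perturbations in $H^1$ create a bump of fixed relative size on the ring before it collapses, and no finite number of conditions on the initial data prevents this. We also determine the order of the time at which a perturbation of a given size can first break the ring.
\end{abstract}
\maketitle

\section{Introduction}
This paper deals with blow-up solutions to the nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}
iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\quad x\in\R^N,
\end{equation}
in the mass supercritical and energy subcritical range
\begin{equation}\label{eq:range}
N\in\{2,3\},\qquad 1+4/N<p<5.
\end{equation}
Let $Q$ be the positive even solution to $Q''-Q+Q^p=0$ in $H^1(\R)$, and put
$$
\alpha=\frac{5-p}{(p-1)(N-1)},\quad \mu=\frac{1-\alpha}{1+\alpha},\quad
\beta=\sqrt{\frac{5-p}{p+3}},\quad q(y)=Q(y)e^{-i\beta y}.
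$$
Note that $0<\alpha<1$. We call a radial solution $u\in C([t_0,0);H^1(\R^N))$ a \emph{collapsing ring} if there are a width $\lambda(t)>0$, a radius $r(t)>0$ and a phase $\theta(t)$ with the following two properties as $t\uparrow0$. We write $\rho=r/\lambda$.
\begin{itemize}
\item[(R1)] Both $\lambda(t)|t|^{-1/(1+\alpha)}$ and $r(t)|t|^{-\alpha/(1+\alpha)}$ have positive finite limits.
\item[(R2)] We have $\lambda^{2/(p-1)}e^{-i\theta}u(t,\lambda z)=W_t(z)+e_t(z)$, where $W_t$ is radial and vanishes for $|z|\le\rho/2$, and
$$
\|W_t\|_{H^2}=O(\rho^{(N-1)/2}),\qquad
\|W_t-q(|\cdot|-\rho)\|_{W^{1,\infty}}+\|e_t\|_{H^1}\to0.
$$
\end{itemize}

Collapse of this type was predicted by Degtyarev, Zakharov and Rudakov \cite{DZR} and studied formally and numerically by Fibich, Gavish and Wang \cite{FGW}. Merle, Rapha\"el and Szeftel \cite[Theorem 1.2]{MRS2} constructed collapsing rings for all $N$ and $p$ in \eqref{eq:range}, and showed that they attain the universal upper bound on the radial blow-up rate. See also Holmer, Perelman and Roudenko \cite{HPR} for $N=p=3$. The theorem in \cite{MRS2} states (R1) and convergence to the ring profile in $L^2$. Its proof gives the finer decomposition
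$$
u=\frac{e^{i\theta}}{\lambda^{2/(p-1)}}P_t\Bigl(\frac{|x|-r}{\lambda}\Bigr)+h,
\qquad \|h\|_{L^2}+\lambda\|\nabla h\|_{L^2}=O(\lambda),
$$
where $P_t\to q$ in the Schwartz class. Cutting off $P_t$ near $y=-\rho/2$, we obtain (R2) with $\|e_t\|_{H^1}=O(\lambda^{1-s_c})$, where $s_c=N/2-2/(p-1)<1$. Only (R1) and (R2) are used below.

In simulations, rings are stable in the radial class but break up once the symmetry is perturbed (see \cite{FGW,BFG}). Their instability to nonradial perturbations is recorded as a conjecture by Merle, Rapha\"el and Szeftel \cite[Section 1.3]{MRS1} and by Donninger and Sch\"orkhuber \cite{DS}. We know of no earlier proof of it for any $N$ or $p$, even at the linear level.

To state our result, fix a unit vector $\omega_0$ and consider a cell on the ring whose diameter is of order $\lambda(t)$:
$$
\Omega(t)=\Bigl\{x:\ \bigl||x|-r(t)\bigr|\le L\lambda(t),\quad
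\Bigl|\frac{x}{|x|}-\omega_0\Bigr|\le\frac{c_1}{\rho(t)}\Bigr\}.
$$

\begin{theorem}\label{thm1}
Assume \eqref{eq:range} and let $u$ be a collapsing ring. There exist positive numbers $c$, $c_1$, $L$, $\varepsilon_0$ and times $t_M\uparrow0$ with $t_{M+1}/t_M\to1$ such that the following holds. Let $\M$ be $H^1(\R^N)$, or any $C^1$ submanifold of finite codimension in $H^1(\R^N)$ that contains $u(t_0)$. Then for all large $M$ there is a solution $u_M\in C([t_0,t_M];H^1)$ to \eqref{eq:NLS} with $u_M(t_0)\in\M$ and
\begin{gather}
\label{eq:small}
\|u_M(t_0)-u(t_0)\|_{H^1}\le\exp(-c|t_M|^{-\mu}),\\
\label{eq:bump}
\int_{\Omega(t_M)}|u_M(t_M)|^2dx\ge(1+\varepsilon_0)\int_{\Omega(t_M)}|u(t_M)|^2dx.
\end{gather}
Moreover, in the scale invariant norm,
\begin{equation}\label{eq:far}
\liminf_{M\to\infty}\ \inf_{x_0,\,g}\
\bigl\|\,|u_M(t_M)|-g(|\cdot-x_0|)\bigr\|_{L^{N(p-1)/2}(\R^N)}>0,
\end{equation}
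where the infimum is over all centers $x_0\in\R^N$ and all radial profiles $g$.
\end{theorem}

The size \eqref{eq:small} is optimal up to the value of $c$.

\begin{theorem}\label{thm2}
Let $u$ be as in Theorem \ref{thm1}. There is a $C>0$ such that, for $\tau$ close to $0$, every solution $\tilde u$ with $\|\tilde u(t_0)-u(t_0)\|_{H^1}\le\exp(-C|\tau|^{-\mu})$ exists on $[t_0,\tau]$ and satisfies $\|\tilde u(t)-u(t)\|_{H^1}\le\exp(-|\tau|^{-\mu})$ there.
\end{theorem}

\begin{remark}
Thus perturbations of size $\delta$ can break the ring when $|t|$ is of order $|\log\delta|^{-1/\mu}$, and not earlier. For the cubic equation in $\R^3$ this is $|\log\delta|^{-3}$. The statement about $\M$ is in contrast with self-similar blow-up, for which Li \cite{Li} proved stability of finite codimension.
\end{remark}

\begin{remark}
Since \eqref{eq:far} involves only the modulus and allows every center, the instability is not caused by a symmetry of \eqref{eq:NLS}. Nor is it a mere bending of the ring. We will see that, at the scale $\lambda$, the modulus $|u_M(t_M)|$ is not close to any function of a single linear coordinate.
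\end{remark}

\begin{remark}
We do not describe $u_M$ after the time $t_M$, and we do not treat $N\ge4$. The corresponding conjecture for the standing rings of the quintic equation \cite{Ra} is not covered either. There, the time that an angular mode spends at unstable wave numbers of order one is too short for our argument.
\end{remark}

Our starting point is an idea of Mizumachi \cite{Mi}, who proved that vortex solitons of large spin are unstable. He observed that a ring of large radius $\rho$ is close to a one-dimensional soliton, and that an angular harmonic of degree $\ell$ acts on it as a transverse wave of wave number $k=\ell/\rho$. The transverse instability of the soliton (Zakharov and Rubenchik \cite{ZR}; see Rousset and Tzvetkov \cite{RT} for the nonlinear theory) is then transferred to the ring by separating a neighborhood of the ring from the far field.

For a collapsing ring, $\rho(t)\to\infty$ and there is no eigenvalue problem. A harmonic of high degree is first neutral, then unstable, and finally almost neutral again. No harmonic is the most unstable one at all times, so those created by the nonlinearity might overtake the one we put in. We cancel them by adjusting the initial data. This is possible because the linearized equation has a right inverse of arbitrarily small exponential size (Lemma \ref{lem:inverse}). We construct it from a comparison of three consecutive time steps, in the spirit of Simon \cite{Si}, and use it in a Liapunov--Perron argument. The last stage of the growth is controlled by a bootstrap of the type used by Guo and Strauss \cite{GS}.

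The paper is organized as follows. In Section 2, we approximate the ring by a planar soliton on bounded intervals of rescaled time. Section 3 collects the spectral properties of that soliton. In Section 4, we carry them over to the linearized flow around the ring. Theorems \ref{thm1} and \ref{thm2} are proved in Section 5.

We close this section with some notation. We identify $\C$ with $\R^2$, so that $f'$ and $f''$ are real differentials, all function spaces are real vector spaces, and $\la\cdot,\cdot\ra$ is the real $L^2$ inner product. Since $p>2$, the function $f''$ is locally H\"older continuous with exponent $\kappa=\min(1,p-2)$. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. Because $u$ is continuous in $H^1$, we may assume that $\lambda$, $r$, $\theta$ and $W_t$ are constant on the intervals of a locally finite partition of $[t_0,0)$.

\section{Approximation by a planar soliton}
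For $\tau$ close to $0$, let $\lambda=\lambda(\tau)$, $\rho=\rho(\tau)$ and
$$
v^\tau(s,z)=\lambda^{2/(p-1)}e^{-i\theta(\tau)}u(\tau+\lambda^2s,\lambda z).
$$
This is again a solution to \eqref{eq:NLS}. We compare it with the one-dimensional soliton
$$
\q(s,y)=e^{i(1+\beta^2)s}q(y+2\beta s),\qquad q^\tau(s,z)=\q(s,|z|-\rho).
$$
Throughout this section $I$ is a fixed compact interval containing $0$, and constants may depend on $I$.

For $1\le j\le p$, let $(\nu_j,j+1)$ be an admissible pair, that is, $\nu_j=4(j+1)/(N(j-1))$. Put $\nu=\nu_p>2$ and
$$
\X=L^\infty H^1\cap L^\nu W^{1,p+1},\qquad \Y=L^1L^2+L^{\nu'}L^{(p+1)'}.
$$
By the Strichartz estimates (see \cite{Ca}), a solution to $iw_s+\Delta w=F$ satisfies $\|w\|_\X\le C(\|w(0)\|_{H^1}+\|F\|_\Y+\|\nabla F\|_\Y)$. If $j_i\ge0$ and $j=1+\sum_{i\ge1}j_i\le p$, then the H\"older and Sobolev inequalities give, on any interval $J\subset I$,
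\begin{equation}\label{eq:product}
\Bigl\|(|w_0|+|\nabla w_0|)\prod_{i\ge1}|w_i|^{j_i}\Bigr\|_{\Y}
\le C|J|^{1-\frac2\nu}\|w_0\|_{L^{\nu_j}W^{1,j+1}}\prod_{i\ge1}\|w_i\|_{L^\infty H^1}^{j_i}.
\end{equation}
By interpolation, the norm of $w_0$ on the right is at most $C\|w_0\|_\X$.

\begin{lemma}\label{lem:approx}
On $I\times\R^N$ we can write $v^\tau=W+e$, where $W$ and $e$ are radial and, as $\tau\uparrow0$,
$$
\sup_{s\in I}\bigl(\|W-q^\tau\|_{W^{1,\infty}}+\|e\|_{H^1}\bigr)\to0,\qquad \|e\|_\X=O(1).
$$
\end{lemma}

\begin{proof}
Let $t=\tau+\lambda^2s$. Since $\lambda^2=o(|\tau|)$, (R1) shows that $\lambda(t)/\lambda(\tau)$ and $r(t)/r(\tau)$ tend to $1$ uniformly in $s\in I$. Rescaling (R2) at time $t$, we get $v^\tau=W+e$, where $\|e\|_{H^1}\to0$, $\|W\|_{H^2}=O(\rho^{(N-1)/2})$, $W=0$ for $|z|\le\rho/3$, and
\begin{equation}\label{eq:W}
W(s,z)=e^{i\vartheta(s)}q(|z|-\rho-d(s))+o(1)\quad\text{in }W^{1,\infty}.
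\end{equation}
Here $\vartheta=\theta(t)-\theta(\tau)$ and $d=(r(t)-r(\tau))/\lambda$.

Regard $v^\tau$ as a function of $s$ and $y=|z|-\rho$. It is bounded in $H^1(-\rho/2,\rho/2)$, and by the equation its time derivative is bounded in $H^{-1}_{loc}$. Every limit as $\tau\uparrow0$ is a solution in $L^\infty(I;H^1(\R))$ to the one-dimensional equation with initial value $q$, and hence equals $\q$. So $v^\tau\to\q$ locally uniformly in $(s,y)$. Comparison with \eqref{eq:W} yields $d(s)\to-2\beta s$ and $e^{i\vartheta(s)}\to e^{i(1+\beta^2)s}$ uniformly. This proves the first claim.

For the second, let $G$ be the solution to $iG_s+\Delta G+f(W)=0$ with $G(0)=W(0)$. Write $e=Z+D$ with $Z=G-W$ and $D=v^\tau-G$. Since
$$
|f(v^\tau)-f(W)|+|\nabla(f(v^\tau)-f(W))|\le C(1+|e|^{p-1})(|e|+|\nabla e|),
$$
\eqref{eq:product} gives $\|D\|_\X=o(1)(1+\|e\|_\X)$. Furthermore $\|G\|_{H^2}\le C\rho^{(N-1)/2}\le C\rho$, because $f\in C^2$ and $N\le3$.

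Let $\chi$ be a cutoff at scale $\rho$, equal to $1$ for $|z|\le\rho/5$ and to $0$ for $|z|\ge\rho/3$. The function $\chi Z=\chi G$ vanishes at $s=0$ and solves the free equation with the source $[\Delta,\chi]G$, which is $O(1)$ in $H^1$. Hence $\|\chi Z\|_\X=O(1)$. For $|z|\ge\rho/5$, the radial Sobolev inequality bounds $Z$ in $W^{1,\infty}$. Therefore
$$
\|(1-\chi)Z\|_{W^{1,p+1}}\le C(1+\|Z\|_{H^1})\le C(1+\|D\|_{H^1}).
$$
Altogether $\|e\|_\X\le C+o(1)\|e\|_\X$. As $\|e\|_\X$ is finite, the lemma follows.
\end{proof}

We now compare the flow near $v^\tau$ with the two linear equations
\begin{align}
\label{eq:lin} iw_s+\Delta w+f'(v^\tau)w&=0,\\
\label{eq:model} iw_s+\Delta w+f'(q^\tau)w&=0.
\end{align}

\begin{lemma}\label{lem:flow}
The following hold on $I$, uniformly for $\tau$ close to $0$.
\begin{enumerate}
\item The solutions to \eqref{eq:lin} and \eqref{eq:model} with initial value $w_0$ are bounded in $\X$ by $C\|w_0\|_{H^1}$. Their difference is $o(1)\|w_0\|_{H^1}$ in $\X$ as $\tau\uparrow0$.
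\item If $\|w_0\|_{H^1}$ is small, the solution to \eqref{eq:NLS} with initial value $v^\tau(0)+w_0$ exists on $I$. It equals $v^\tau+w+R(w_0)$, where $w$ solves \eqref{eq:lin} with $w(0)=w_0$, $R(0)=0$, and
$$
\|R(w_0)-R(\tilde w_0)\|_\X\le C(\|w_0\|_{H^1}+\|\tilde w_0\|_{H^1})^\kappa\|w_0-\tilde w_0\|_{H^1}.
$$
\end{enumerate}
Apart from the comparison with \eqref{eq:model}, the same statements hold for the flow near $u$ on any fixed compact subinterval of $[t_0,0)$.
\end{lemma}

\begin{proof}
For functions $v_1$, $v_2$, put $g=f'(v_1+v_2)-f'(v_1)$ and $m=1+|v_1|+|v_2|$. Then
\begin{equation}\label{eq:pointwise}
|g|\le Cm^{p-2}|v_2|,\qquad
|\nabla g|\le Cm^{p-2}|\nabla v_2|+Cm^{p-2-\kappa}|v_2|^\kappa|\nabla v_1|.
\end{equation}
First take $v_1=W$ and $v_2=e$. Then $gw$ and $\nabla(gw)$ are bounded by sums of products of the type \eqref{eq:product}. Each product contains a positive power of $|e|$, except for $|\nabla e||w|$. That term is small too, because $\|e\|_{L^{\nu_2}W^{1,3}}\to0$ by Lemma \ref{lem:approx} and interpolation. Hence
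$$
\|gw\|_\Y+\|\nabla(gw)\|_\Y=o(1)\|w\|_\X.
$$
Since $f'(q^\tau)$ is bounded in $W^{1,\infty}$ and $f'(W)-f'(q^\tau)\to0$ in $W^{1,\infty}$, we obtain (1).

Next let $\mathcal N(w)=f(v^\tau+w)-f(v^\tau)-f'(v^\tau)w$. The difference $\mathcal N(w)-\mathcal N(\tilde w)$ is an average of the functions $g\,(w-\tilde w)$, where $v_1=v^\tau$ and $v_2$ lies on the segment from $\tilde w$ to $w$. Apply \eqref{eq:pointwise} with $|v_1|\le C+|e|$ and $|\nabla v_1|\le C+|\nabla e|$, and then \eqref{eq:product}. For $\|w\|_\X,\|\tilde w\|_\X\le1$, the difference and its gradient are bounded in $\Y$ by
$$
C(\|w\|_\X+\|\tilde w\|_\X)^\kappa\|w-\tilde w\|_\X.
$$
The contraction principle gives (2). On a fixed compact interval, use the same estimates with $W=0$ and $e=u$, after dividing the interval into short pieces.
\end{proof}

\section{Spectrum of the linearized operator around the soliton}
A transverse perturbation of $\q$ with wave number $k\ge0$ is governed by
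\begin{equation}\label{eq:frozen}
i\varphi_s+\varphi_{yy}-k^2\varphi+f'(\q)\varphi=0.
\end{equation}
We measure it in the norm $\|\varphi\|_{(k)}^2=\|\varphi_y\|_{L^2}^2+(1+k^2)\|\varphi\|_{L^2}^2$. The substitution $\varphi(s,y)=e^{i(1-\beta^2)s-i\beta y}(a+ib)(s,y+2\beta s)$ changes this norm by a bounded factor, and turns \eqref{eq:frozen} into
$$
a_s=\B b,\quad b_s=-\A a,\qquad \A=L_++k^2,\quad \B=L_-+k^2,
$$
where $L_+=-\partial_y^2+1-pQ^{p-1}$ and $L_-=-\partial_y^2+1-Q^{p-1}$.

We use the following standard facts (see Weinstein \cite{We}). The operator $L_-$ is nonnegative. The operator $L_+$ has exactly one negative eigenvalue. It is simple and equals $-k_c^2=-(p-1)(p+3)/4$, with eigenfunction $Q^{(p+1)/2}$. Since $p<5$, we have $L_+\ge0$ on $Q^\perp$, and for $k=0$ the flow grows at most polynomially in $H^1$.

For $k>0$, the self-adjoint operator $\B^{1/2}\A\B^{1/2}$ is a relatively compact perturbation of $\B^2$, and it has as many negative eigenvalues as $\A$. So for $0<k<k_c$ it has exactly one, which we denote by $-\gamma(k)^2$ with $\gamma(k)>0$. We put $\gamma(k)=0$ for $k=0$ and for $k\ge k_c$. Let $I_\delta=[\delta,k_c-\delta]$.

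\begin{lemma}\label{lem:frozen}
The function $\gamma$ is continuous. Let $\gamma_*=\max\gamma$, and let $\varphi$ be any $H^1$ solution to \eqref{eq:frozen}.
\begin{enumerate}
\item For every $\eta>0$ there are $\delta,C>0$ such that
$$
\|\varphi(s)\|_{(k)}\le Ce^{(\gamma_*+\eta/2)|s|}\|\varphi(0)\|_{(k)}\quad\text{for all }k\ge0,\ s\in\R.
$$
If $k\notin(\delta,k_c-\delta)$, the same bound holds with $\gamma_*$ replaced by $0$.
\item Let $\delta>0$. For $k\in I_\delta$ there are numbers $c_\pm$, linear in $\varphi$, and $c_\circ\ge0$ such that
\begin{gather}
\label{eq:tri}
\|\varphi(s)\|_{(k)}\asymp|c_+|e^{\gamma(k)s}+|c_-|e^{-\gamma(k)s}+c_\circ,\\
\label{eq:obs}
|\Lambda(\varphi(0))|\ge C^{-1}|c_+|-C(|c_-|+c_\circ),\qquad
\Lambda(\varphi):=\Re\int_{-L}^L\bar q\varphi\,dy.
\end{gather}
The number $L$ and all constants depend only on $\delta$ and $p$. There is a solution with $c_+=1$ and $c_-=c_\circ=0$.
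\end{enumerate}
\end{lemma}

\begin{proof}
Let $k>0$ and $\gamma=\gamma(k)$. The energy $H=\la\A a,a\ra+\la\B b,b\ra$ is conserved. Put $J=\la\B^{-1}a,a\ra$. Then $\la\A a,a\ra\ge-\gamma^2J$, so $\la\B b,b\ra\le H+\gamma^2J$ and
$$
|J_s|=2|\la a,b\ra|\le2J^{1/2}(|H|^{1/2}+\gamma J^{1/2}).
$$
This bounds $J$, and hence $\|b\|_{H^1}$. Since $\la\A a,a\ra\le H$ and $\|a\|_{L^2}^2\le J^{1/2}\la\B a,a\ra^{1/2}$, it also bounds $\|a\|_{H^1}$. We find that the flow has norm at most $C_k(1+|s|)e^{\gamma(k)|s|}$.

A change of $k^2$ is a bounded perturbation of the generator. So every $k_0\ge0$ has a neighborhood in which the flow is bounded by $Ce^{(\gamma(k_0)+\eta/2)|s|}$. For $k\ge k_c+1$ we have $H\asymp\|\varphi\|_{(k)}^2$ uniformly in $k$.

For $0<k<k_c$, the simple eigenvalue $-\gamma(k)^2$ and its normalized eigenfunction $\chi_k$ can be taken continuous in $k$. With $a_k=\B^{1/2}\chi_k$, we have the solutions $e^{\pm\gamma s}\Phi_\pm$, where $\Phi_\pm=(a_k,\pm\gamma\B^{-1}a_k)$. The bounds just proved therefore show that $\gamma(k)\to0$ as $k\to0$ and as $k\to k_c$. So $\gamma$ is continuous, and (1) follows by compactness.

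For $k\in I_\delta$, the form $H$ is nondegenerate and has Morse index one. Its restriction to the span of $\Phi_\pm$ has signature $(1,1)$. So $H$ is coercive on the $H$-orthogonal complement of that span, which is invariant under the flow. This gives \eqref{eq:tri}, with constants that are uniform by continuity in $k$. Finally, $\la L_+a_k,a_k\ra<0$ forces $\la a_k,Q\ra\ne0$. Hence $|\int_{-L}^LQa_k\,dy|$ is bounded below on $I_\delta$ when $L$ is large. As $\Lambda(\varphi(0))=\int_{-L}^LQa(0)\,dy$, we obtain \eqref{eq:obs}.
\end{proof}

\section{The linearized flow around the ring}
Let $Y$ be a real spherical harmonic of degree $\ell$, normalized in $L^2(S^{N-1})$. Let $H_Y$ be the space of $H^1$ functions of the form $g(|z|)Y(z/|z|)$ with complex $g$. As $Y$ runs through an orthonormal basis, these spaces give an orthogonal decomposition of $H^1$. Each of them is invariant under \eqref{eq:lin} and \eqref{eq:model}. We define the \emph{profile} $\varphi$ of $w\in H_Y$ by
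$$
w(z)=|z|^{-(N-1)/2}\varphi(|z|-\rho)Y(z/|z|).
$$
The next lemma separates the part of a solution that sees the ring from the part that stays in the far field.

\begin{lemma}\label{lem:limit}
Let $\tau_j\uparrow0$, and let $Y_j$ have degree $\ell_j$ with $\ell_j/\rho(\tau_j)\to k\in[0,\infty]$. Let $w_j\in C(I;H_{Y_j})$ solve \eqref{eq:lin} with $\tau=\tau_j$ and $\|w_j(0)\|_{H^1}\le1$. Along a subsequence, the profiles of $w_j$ converge in $C(I;L^2_{loc})$ to a limit $\varphi$. This limit is an $H^1$ solution to \eqref{eq:frozen} if $k<\infty$, and is zero if $k=\infty$. Moreover, there is a constant $d\ge0$ such that
\begin{equation}\label{eq:norm}
\|w_j(s)\|_{H^1}^2\to\mathfrak n(s)^2:=d^2+\|\varphi(s)\|_{(k)}^2\quad\text{uniformly on }I.
\end{equation}
For $k=\infty$ the last term is understood to be zero.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:flow} we may assume that $w_j$ solves \eqref{eq:model}. Its profile $\varphi_j$ is bounded in $L^2$ and in $H^1_{loc}$, and it solves
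$$
i\partial_s\varphi_j+\partial_y^2\varphi_j
-\frac{\ell_j(\ell_j+N-2)+(N-1)(N-3)/4}{(\rho+y)^2}\varphi_j+f'(\q)\varphi_j=0.
$$
If $k<\infty$, the convergence follows by compactness. If $k=\infty$, the bound on the angular derivatives of $w_j$ gives $\varphi_j\to0$ in $C(I;L^2_{loc})$.

Put $V=f'(q^\tau)$. Differentiating $\|w\|_{L^2}^2$ and $\|\nabla w\|_{L^2}^2-\la Vw,w\ra$ along \eqref{eq:model}, we get
$$
\|w(s)\|_{H^1}^2-\|w(0)\|_{H^1}^2
=\bigl[\la Vw,w\ra\bigr]_0^s+\int_0^s\bigl(2\la iVw,w\ra-\la V_sw,w\ra\bigr)ds'.
$$
The same identity holds for $\|\varphi\|_{(k)}^2$ with $V=f'(\q)$. The right-hand side contains no derivative of $w$, and $V$ and $V_s$ decay exponentially in $y$. So it passes to the limit uniformly in $s$. This proves \eqref{eq:norm} with $d^2=\lim\|w_j(0)\|_{H^1}^2-\|\varphi(0)\|_{(k)}^2$, which is nonnegative by lower semicontinuity.
\end{proof}

We now fix the constants. Let $\gamma_1=\gamma_*/(1+\kappa/3)$. Choose $0<k_-<k_+$ and $D\in(0,1/4)$ such that
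$$
\gamma(k)>\gamma_1\quad\text{for }k\in I_*:=[k_-,\,k_+/(1-2D)].
$$
Next choose $\eta>0$ such that
\begin{equation}\label{eq:eta}
\gamma_*+\eta<(1+\kappa/2)\gamma_1,\qquad 10\eta\le\kappa\gamma_1D.
\end{equation}
Take $\delta$ as in Lemma \ref{lem:frozen} (1), so small that $I_*$ lies in the interior of $I_\delta$. Take $L$ as in Lemma \ref{lem:frozen} (2).

Let $S$ be a large number, to be fixed below. Pick $t_1\in(t_0,0)$ so close to $0$ that $S\lambda(t)^2<|t|$ for $t\ge t_1$, and put $t_{n+1}=t_n+S\lambda(t_n)^2$ for $n\ge1$. By (R1) we have $t_n\uparrow0$, and $|t_{n+1}|^{-\mu}-|t_n|^{-\mu}$ has a positive limit. Hence, with some $c_0>0$,
\begin{equation}\label{eq:rho}
|t_n|^{-\mu}\asymp n,\qquad \rho(t_n)=(1+o(1))c_0Sn.
\end{equation}
With a harmonic of degree $\ell$ we associate the nonincreasing sequence of wave numbers
$$
k_n=\ell/(c_0Sn).
$$
A perturbation $h$ of $u(t_n)$ is measured in the norm
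$$
\|h\|_n=\|w\|_{H^1},\qquad w(z)=\lambda(t_n)^{2/(p-1)}e^{-i\theta(t_n)}h(\lambda(t_n)z).
$$
For $h\in H_Y$, we let $\Lambda_n(h)$ be the value of $\Lambda$ on the profile of $w$. For a sequence $(h_n)$ we abbreviate $\|h_n\|_n$ to $\|h_n\|$.

By Lemma \ref{lem:flow}, the values $h_n=\tilde u(t_n)-u(t_n)$ for a nearby solution $\tilde u$ satisfy
\begin{equation}\label{eq:rec}
h_{n+1}=U_nh_n+R_n(h_n).
\end{equation}
Here $U_n$ is the linearized flow from $t_n$ to $t_{n+1}$, which is invertible. Moreover $R_n(0)=0$, and on a ball whose radius is independent of $n$,
\begin{equation}\label{eq:R}
\|R_n(h)-R_n(\tilde h)\|_{n+1}\le C(\|h\|_n+\|\tilde h\|_n)^\kappa\|h-\tilde h\|_n.
\end{equation}
We call $(h_n)$ a \emph{linear solution} if $h_{n+1}=U_nh_n$ for all $n\ge0$.

\begin{lemma}\label{lem:step}
There are $K,c_2>0$ such that for every large $S$ there is an $n_0$ with the following properties. Let $n\ge n_0$, let $Y$ be any harmonic, and let $(h_n)$ be a linear solution in $H_Y$.
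\begin{enumerate}
\item We have $\|h_{n+1}\|\le e^{(\gamma_*+\eta)S}\|h_n\|$.
\item If $k_n\notin I_\delta$, then $e^{-\eta S}\|h_n\|\le\|h_{n+1}\|\le e^{\eta S}\|h_n\|$.
\item If $k_n\in I_\delta$ and $\|h_n\|\ge K\|h_{n-1}\|$, then
$$
\|h_{n+1}\|\ge c_2e^{\gamma(k_n)S}\|h_n\|,\qquad |\Lambda_n(h_n)|\ge c_2\|h_n\|.
$$
\item If $k_n\in I_\delta$, then some nonzero linear solution in $H_Y$ satisfies $\|h_{n+1}\|\ge2K\|h_n\|$. Every two-dimensional space of linear solutions in $H_Y$ contains one with $\|h_{n+1}\|<K\|h_n\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that one of the statements fails along a sequence $n\to\infty$. Normalize $\|h_n\|=1$, pass to a subsequence with $k_n\to k\in[0,\infty]$, and apply Lemma \ref{lem:limit} with $\tau=t_n$ and $I=[-2S,2S]$. Since $\lambda(t_{n\pm1})/\lambda(t_n)\to1$, we have
$$
\mathfrak n(0)=1,\qquad \|h_{n\pm1}\|\to\mathfrak n(\pm S),\qquad \Lambda_n(h_n)\to\Lambda(\varphi(0)).
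$$
So it suffices to check strict versions of the inequalities in the limit. The constants $C$ in this proof are independent of $S$ and $K$.

The bounds of Lemma \ref{lem:frozen} (1) hold for $\mathfrak n$ in both directions of time. They give (1) and (2) once $Ce^{\eta S/2}<e^{\eta S}$.

In (3) we have $\mathfrak n(-S)\le1/K$, so \eqref{eq:tri} yields $|c_-|+c_\circ+d\le C/K$. If $K$ is large, it follows that $|c_+|\ge1/C$. Now \eqref{eq:tri} and \eqref{eq:obs} give $\mathfrak n(S)\ge e^{\gamma(k)S}/C$ and $|\Lambda(\varphi(0))|\ge1/C$.

For the first part of (4), let the profile at time $t_n$ be a fixed compactly supported function close to the initial value of the solution with $c_+=1$ and $c_-=c_\circ=0$. Then $d=0$, and $\mathfrak n(S)/\mathfrak n(0)\ge e^{\gamma(k)S}/C>2K$ for large $S$. For the second part, apply Lemma \ref{lem:limit} to an orthonormal basis of the space at time $t_n$. A suitable fixed combination of the two basis vectors has norm one and a limit with $c_+=0$. For this combination $\mathfrak n(S)\le C<K$.
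\end{proof}

By orthogonality, (1) holds for all linear solutions in $H^1$. We fix $S$ so large that, in addition,
\begin{equation}\label{eq:S}
e^{\eta S}\ge K,\qquad c_2e^{\gamma(k)S}\ge2K\ \text{ on }I_\delta,\qquad
c_2e^{\gamma(k)S}\ge e^{\gamma_1S}\ \text{ on }I_*.
\end{equation}
From now on constants may depend on $S$ and on the first $n_0$ steps, but not on $Y$ or $M$.

The \emph{window} of $Y$ is the set of $n\ge n_0$ with $k_n\in I_\delta$. If it is not empty, it is an interval $[n_-,n_+]$ of integers. In that case we use Lemma \ref{lem:step} (4) to choose a nonzero linear solution $\zeta=\zeta^Y$ in $H_Y$ with $\|\zeta_{n_-+1}\|\ge2K\|\zeta_{n_-}\|$. We take its radial factor to depend only on $\ell$. By Lemma \ref{lem:step} (2), (3) and \eqref{eq:S},
\begin{align}
\label{eq:zeta1}
\|\zeta_{n+1}\|&\ge2K\|\zeta_n\| &&\text{for }n_-\le n\le n_+,\\
\label{eq:zeta2}
\|\zeta_n\|&\le Ce^{\eta S(m-n)}\|\zeta_m\| &&\text{for }0\le n\le m.
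\end{align}

The solution of an inhomogeneous problem with zero initial value may grow at a fixed exponential rate. The next lemma shows that a suitable initial value removes this growth in all harmonics at once.

\begin{lemma}\label{lem:inverse}
For every large $M$ there is a linear map $\mathcal G_M$ from sequences $(g_n)_{1\le n\le M}$ in $H^1$ to sequences $(h_n)_{0\le n\le M}$ in $H^1$ such that
$$
h_{n+1}=U_nh_n+g_{n+1}\quad(0\le n<M),\qquad
\max_n\|h_n\|\le e^{3\eta SM}\max_n\|g_n\|.
$$
\end{lemma}

\begin{proof}
First suppose that the source has a single nonzero term $g_m\in H_Y$. Let $(p_n)$ be the linear solution with $p_m=g_m$. We look for a solution of the form
\begin{equation}\label{eq:green}
h_n=-\sigma\zeta_n\quad(n<m),\qquad h_n=p_n-\sigma\zeta_n\quad(n\ge m),
\end{equation}
with $\sigma\in\R$ chosen so that
\begin{equation}\label{eq:greenbd}
\max_{0\le n\le M}\|h_n\|\le Ce^{2\eta SM}\|g_m\|.
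\end{equation}
If the window does not meet $[m,M]$, we omit the term $\sigma\zeta$ and use Lemma \ref{lem:step} (2).

Otherwise let $m'=\max(m,n_-)$. Then $\|p_n\|\le Ce^{\eta SM}\|g_m\|$ for $m\le n\le m'$. Say that a nonzero linear solution \emph{expands at $n$} if its norm grows by a factor at least $K$ from $n$ to $n+1$. We can choose $\sigma$ so that $p-\sigma\zeta$ does not expand at $n_+$. This is clear if $p$ is a multiple of $\zeta$. If not, it follows from Lemma \ref{lem:step} (4), because $\zeta$ does expand at $n_+$.

By Lemma \ref{lem:step} (3), a solution that expands at one point of the window expands at all later points of the window. So $p-\sigma\zeta$ expands nowhere in the window. Using this at $m'$ together with \eqref{eq:zeta1}, we get
$$
2K\|\sigma\zeta_{m'}\|-\|p_{m'+1}\|\le K\|p_{m'}\|+K\|\sigma\zeta_{m'}\|.
$$
Hence $\|\sigma\zeta_{m'}\|\le C\|p_{m'}\|$, and \eqref{eq:zeta2} gives \eqref{eq:greenbd} for $n\le m'$. After $m'$, the norm of $p-\sigma\zeta$ grows by at most $\max(K,e^{\eta S})=e^{\eta S}$ in each step. This proves \eqref{eq:greenbd}.

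Now sum the solutions \eqref{eq:green} over $m$, and then over an orthonormal basis of harmonics. For every source we obtain a solution with
$$
\sum_n\|h_n\|^2\le CM^2e^{4\eta SM}\sum_n\|g_n\|^2.
$$
Let $\mathcal G_Mg$ be the solution that minimizes the left-hand side. It depends linearly on $g$, and it satisfies the stated bound for large $M$.
\end{proof}

\section{Instability of collapsing rings}
We first build a linear solution that is concentrated in the cell $\Omega(t_M)$ at time $t_M$ and decays backward at almost the maximal rate. Put
$$
M'=\lceil(1-D)M\rceil,\qquad E_n=e^{-\gamma_1S(M-n)},\qquad E=E_{M'}\asymp e^{-\gamma_1SDM}.
$$
Let $v=v^{t_M}(0)$, and let $\Omega=\lambda(t_M)^{-1}\Omega(t_M)$ be the rescaled cell.

\begin{lemma}\label{lem:spot}
There are $c_1,c_3>0$ such that for all large $M$ there is a linear solution $(\psi_n)$ with
$$
\|\psi_n\|\le E_n\ \ (M'\le n\le M),\qquad \|\psi_n\|\le E\ \ (n\le M'),\qquad
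\|\psi_0\|\le Ce^{\eta SM}E^2.
$$
Moreover, the rescaled function $w$ associated with $\psi_M$ satisfies $\Re\int_\Omega\bar vw\,dz\ge c_3$.
\end{lemma}

\begin{proof}
Let $\rho=\rho(t_M)$, and let $\mathcal D$ be the set of degrees $\ell$ with $k_M\in[k_-,k_+]$. Let $M''=\lceil(1-2D)M\rceil$. If $\ell\in\mathcal D$, then $k_n\in I_*$ for $M''\le n\le M$. For large $M$, the window therefore contains $[M''-1,M]$.

Normalize $\zeta^Y$ so that $\|\zeta^Y_M\|=1$ and $\Lambda_M(\zeta^Y_M)\ge0$. By \eqref{eq:zeta1}, Lemma \ref{lem:step} (3) and \eqref{eq:S},
$$
\Lambda_M(\zeta^Y_M)\ge c_2,\qquad \|\zeta^Y_n\|\le E_n\quad(M''\le n\le M).
$$
For $n\le M''$, \eqref{eq:zeta2} gives $\|\zeta^Y_n\|\le Ce^{\eta SM}E^2$. By \eqref{eq:eta} this is at most $E$ for large $M$.

Let $Z_\ell(\omega)=\sum_{\deg Y=\ell}Y(\omega_0)Y(\omega)$ be the zonal harmonic with pole $\omega_0$. Since $Z_\ell(\omega_0)\asymp\ell^{N-2}$, we have $Z:=\sum_{\ell\in\mathcal D}Z_\ell(\omega_0)\asymp\rho^{N-1}$. Define
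$$
\psi_n=Z^{-1/2}\sum_{\ell\in\mathcal D}\ \sum_{\deg Y=\ell}Y(\omega_0)\,\zeta^Y_n.
$$
By orthogonality, $\psi$ inherits the norm bounds of the $\zeta^Y$.

On a great circle through $\omega_0$, the function $Z_\ell$ is a trigonometric polynomial of degree at most $\ell\le C\rho$, and its modulus is largest at $\omega_0$. By Bernstein's inequality, $Z_\ell\ge Z_\ell(\omega_0)/2$ on the cap $|\omega-\omega_0|\le c_1/\rho$ if $c_1$ is small. This cap has measure $\asymp\rho^{1-N}$. Also, $v-q(|\cdot|-\rho)\to0$ uniformly on $\Omega$, by (R2) and the radial Sobolev inequality. Integrating first in the radial variable, we obtain
$$
\Re\int_\Omega\bar vw\,dz
=\frac{\rho^{(N-1)/2}}{Z^{1/2}}\sum_{\ell\in\mathcal D}\bigl(\Lambda_M(\zeta^Y_M)+o(1)\bigr)
\int_{|\omega-\omega_0|\le c_1/\rho}Z_\ell\,d\omega.
$$
The right-hand side is bounded below by a positive multiple of $\rho^{-(N-1)/2}Z^{1/2}\asymp1$.
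\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\varepsilon\in(0,1)$ be a small number independent of $M$. We construct a solution to \eqref{eq:rec} close to $\varepsilon\psi$.

\smallskip
\emph{Step 1. The constraint.} Finite sums of the spaces $H_Y$ are dense in $H^1$. So the tangent space of $\M$ at $u(t_0)$ has a finite-dimensional complement $F$ that lies in such a finite sum. Near $u(t_0)$, the manifold $\M$ is a $C^1$ graph over its tangent space with values in $F$. Hence there is a Lipschitz map $\Xi$, defined near $0\in H^1$ and taking values in $F$, such that
$$
\Xi(0)=0,\qquad u(t_0)+h+\Xi(h)\in\M.
$$
If $\M=H^1$, take $\Xi=0$. Let $\mathcal U\xi$ denote the linear solution with initial value $\xi$. For a fixed degree we have $k_n\to0$, so Lemma \ref{lem:step} (2) gives
$$
\|(\mathcal U\xi)_n\|\le Ce^{\eta Sn}\|\xi\|_0\quad\text{for }\xi\in F.
$$

\smallskip
\emph{Step 2. The interval $0\le n\le M'$.} Consider the set of sequences with $\max_{n\le M'}\|h_n-\varepsilon\psi_n\|\le E^{1+\kappa/2}$. On this set $\|h_n\|\le2E$. Define
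$$
\Psi(h)=\tilde h+\mathcal U\,\Xi(\tilde h_0),\qquad
\tilde h=\varepsilon\psi+\mathcal G_{M'}\bigl((R_{n-1}(h_{n-1}))_{1\le n\le M'}\bigr).
$$
By \eqref{eq:R} and Lemmas \ref{lem:inverse} and \ref{lem:spot},
$$
\max_n\|\Psi(h)_n-\varepsilon\psi_n\|
\le Ce^{\eta SM}\bigl(e^{\eta SM}E^2+e^{3\eta SM}E^{1+\kappa}\bigr)
\le Ce^{4\eta SM}E^{1+\kappa}.
$$
Similarly, $\Psi$ has Lipschitz constant at most $Ce^{4\eta SM}E^\kappa$. By \eqref{eq:eta}, $e^{4\eta SM}\le CE^{-2\kappa/5}$. So for large $M$ the map $\Psi$ is a contraction of this set into itself.

Its fixed point $h$ solves \eqref{eq:rec} for $n<M'$, and $u(t_0)+h_0\in\M$. Let $u_M$ be the solution to \eqref{eq:NLS} with this initial value. Since $\|h_0\|\le2E$, \eqref{eq:small} follows from \eqref{eq:rho}.

\smallskip
\emph{Step 3. The interval $M'\le n\le M$.} Continue $h$ by \eqref{eq:rec}, and put $\xi_n=h_n-\varepsilon\psi_n$. Suppose that $\|\xi_j\|\le\varepsilon E_j$ for $M'\le j<n$. Then Lemma \ref{lem:step} (1) and \eqref{eq:R} give
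$$
\|\xi_n\|\le e^{(\gamma_*+\eta)S(n-M')}E^{1+\kappa/2}
+C\sum_{j=M'}^{n-1}e^{(\gamma_*+\eta)S(n-1-j)}(2\varepsilon E_j)^{1+\kappa}.
$$
By the first inequality in \eqref{eq:eta}, the first term is $o(1)E_n$ as $M\to\infty$, uniformly in $n$. For the same reason the sum is dominated by its last term. Hence
\begin{equation}\label{eq:error}
\|\xi_n\|\le\bigl(o(1)+C\varepsilon^{1+\kappa}\bigr)E_n.
\end{equation}
For small $\varepsilon$ and large $M$ this closes the induction. Thus $u_M$ exists on $[t_0,t_M]$, and \eqref{eq:error} holds for $n=M$.

Let $v_M$ be $u_M(t_M)$ in the rescaled variables. Since $\|v\|_{L^2(\Omega)}\le C$, Lemma \ref{lem:spot} and \eqref{eq:error} yield
\begin{equation}\label{eq:excess}
\int_\Omega(|v_M|^2-|v|^2)\,dz\ge2\Re\int_\Omega\bar v(v_M-v)\,dz
\ge2c_3\varepsilon-C\varepsilon^{1+\kappa}-o(1).
\end{equation}
We fix $\varepsilon$ so small that the right-hand side is at least $c_3\varepsilon$ for large $M$. This proves \eqref{eq:bump}.

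\smallskip
\emph{Step 4. Proof of \eqref{eq:far}.} Suppose that the infimum tends to zero along a subsequence. Use the rescaled variables, with the origin moved to $\rho(t_M)\omega_0$. The norm in \eqref{eq:far} is unchanged, and $v_M-v$ is bounded in $H^1$. After passing to a further subsequence, $|v_M|$ converges in $L^2_{loc}$ to
$$
G(z)=|q(z\cdot\omega_0)+w_\infty(z)|,\qquad w_\infty\in H^1(\R^N).
$$
Thus $G-Q(z\cdot\omega_0)\in L^2(\R^N)$, and this difference is not zero by \eqref{eq:excess}. Since $N(p-1)/2>2$, the function $G$ is also an $L^2_{loc}$ limit of functions that are radial about some points $z_M$.

If a subsequence of $z_M$ converges, then $G$ is radial about its limit. The difference between $Q(z\cdot\omega_0)$ and any rotation of it about that point then lies in $L^2$, which is false.

Otherwise we may assume that $|z_M|\to\infty$ and that $z_M/|z_M|$ converges. Then $G$ is invariant under translations along a unit vector $\omega_1$ orthogonal to the limit. Hence $G(z)=\lim_{a\to\infty}Q((z+a\omega_1)\cdot\omega_0)$ in $L^2_{loc}$. This limit is either $Q(z\cdot\omega_0)$ or $0$, and both are impossible. The proof of Theorem \ref{thm1} is complete.
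\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $h_n=\tilde u(t_n)-u(t_n)$. By Lemma \ref{lem:step} (1) and \eqref{eq:R},
$$
\|h_n\|\le Ce^{(\gamma_*+2\eta)Sn}\|h_0\|
$$
as long as these norms stay below a fixed small number. Lemma \ref{lem:flow} extends the bound to the times between $t_n$ and $t_{n+1}$. Choose $M$ with $t_{M-1}<\tau\le t_M$. Then $M\asymp|\tau|^{-\mu}$ by \eqref{eq:rho}, and for $n\le M$ the norms $\|\cdot\|_n$ and $\|\cdot\|_{H^1}$ differ by at most a fixed power of $M$. The assertion follows by taking the constant $C$ in the theorem large enough.
\end{proof}

\end{document}
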